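\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Tautological classes of elliptic surfaces and surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tautological ring of a simply-connected minimal symplectic $4$-manifold with $b^+>1$ and Kodaira dimension one is finite-dimensional. Thus the generalised Miller--Morita--Mumford classes of all smooth bundles with such a fibre vanish above a fixed degree. For simply-connected minimal surfaces of general type with $p_g>0$, we show that every smooth family with trivial monodromy on cohomology has a rational canonical class, whose square is $p_1+2e$. It follows that the tautological ring detects exotic smooth structures. The proofs use relations among families Seiberg--Witten invariants, obtained by localisation on a moduli space of $U(3)$ monopoles.
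\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tautological classes}

Let $X$ be a closed, oriented, simply-connected smooth $4$-manifold and $E\to B$ a smooth oriented bundle with fibre $X$. Let $p_1$ and $e$ be the Pontryagin and Euler classes of the vertical tangent bundle $T(E/B)$. The \emph{tautological classes} of $E$ are
\[
\kappa_{p_1^ae^b}=\int_{E/B}p_1^ae^b\in H^{4(a+b-1)}(B;\Q).
\]
For the universal bundle they generate the \emph{tautological ring} $R^*(X)\subseteq H^*(BDiff(X);\Q)$, where $Diff(X)$ is the group of orientation preserving diffeomorphisms.

In dimension two there is a dichotomy. The tautological ring of the sphere is a polynomial ring. In higher genus it is finite-dimensional, and Looijenga \cite{loo} found the degree above which it vanishes. Higher dimensions have been studied in \cite{gri,ggrw,rw,hllrw,pri}. Randal-Williams \cite{rw} proved that $R^*(X)$ is finitely generated and used torus actions to bound its Krull dimension from below. His upper bounds come from trace identities and the families signature theorem, which do not see the smooth structure.

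Baraglia \cite{bar} brought gauge theory to the subject. He found further relations when $X$ is definite, and computed $R^*(\CP^2)$ and $R^*(\CP^2\#\CP^2)$. His relations come from the reducible solution of the Seiberg--Witten equations, and they hold for all smooth structures alike. Two questions remain. What does gauge theory say about $R^*(X)$ when $X$ is indefinite? Does $R^*(X)$ depend on the smooth structure?

\subsection{Main results}

Assume that $b^+(X)>1$. For a characteristic class $c\in H^2(X;\Z)$ put
\[
d(c)=(c^2-2\chi(X)-3\sigma(X))/8.
\]
The class $c$ is \emph{basic} if its Seiberg--Witten invariant $SW(c)$ is non-zero. The manifold has \emph{simple type} if $d(c)=0$ for all basic $c$.

\begin{definition}
Let $X$ have simple type. We say that $X$ is of \emph{elliptic type} if its basic classes span a non-zero isotropic subspace $U\subset H^2(X;\Q)$. We say that $X$ is of \emph{general type} if there is a basic class $K$ with $K^2>0$ such that $K\cdot c<K^2$ for all other basic classes $c$.
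\end{definition}

Minimal symplectic manifolds of Kodaira dimension one are of elliptic type (see \S\ref{sec:exotic}). These include the minimal properly elliptic surfaces with $p_g>0$, such as $E(n)$ for $n\ge3$. Further examples are the exotic $K3$ surfaces obtained by knot surgery with a non-trivial Alexander polynomial \cite{fs}. Minimal complex surfaces of general type with $p_g>0$ are of general type, since their only basic classes are $\pm K$ \cite{mor}.

Our main result is a vanishing theorem.

\begin{theorem}\label{thm:main}
If $X$ is of elliptic type, then $R^*(X)$ is a finite-dimensional vector space. That is, there is an integer $N(X)$ such that, for every smooth oriented bundle with fibre $X$, all products of tautological classes of total degree greater than $N(X)$ vanish.
\end{theorem}

Nothing is assumed about the base or the monodromy, and the bundle need not carry a fibrewise complex or symplectic structure. Baldridge \cite{bal} showed that such an $X$ has no circle action. Theorem \ref{thm:main} shows that even a continuous map $BS^1\to BDiff(X)$ kills all tautological classes of positive degree.

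In a holomorphic family, the relative canonical class has square $p_1+2e$. Our second result is that this persists for smooth families of manifolds of general type.

\begin{theorem}\label{thm:canonical}
Let $X$ be of general type. Let $E\to B$ be a smooth family over a closed oriented manifold, with trivial monodromy on $H^2(X;\Z)$. Then there is a unique class $K_E\in H^2(E;\Q)$ which restricts to $K$ on the fibres and satisfies
\[
K_E^2=p_1+2e.
\]
\end{theorem}

Together these results answer the second question.

\begin{theorem}\label{thm:exotic}
Let $X$ be a simply-connected, non-spin, minimal complex surface with $p_g>0$. Let $Y=\#^{b^+}\CP^2\,\#^{b^-}\overline{\CP}{}^2$ be the connected sum homeomorphic to $X$. Then some polynomial in the tautological classes is zero in $R^*(X)$ and is not nilpotent in $R^*(Y)$. In particular, the kernel of
\[
H^*(BHomeo(X);\Q)\to H^*(BDiff(X);\Q)
\]
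is infinite-dimensional.
\end{theorem}

For example, $E(3)$ is homeomorphic to $\#^5\CP^2\,\#^{29}\overline{\CP}{}^2$. The tautological ring of the first is finite-dimensional and that of the second is not.

\begin{remark}
The proof gives no explicit value for $N(X)$. We also do not decide whether $R^*(X)$ is finite-dimensional when $X$ is of general type or is the standard $K3$ surface.
\end{remark}

\subsection{Idea behind main results}

We study the monopole equations for a $U(3)$ connection and three spinors, perturbed by a large self-dual harmonic form. The spinors satisfy no a priori bound. However, there is a gap in the possible values of their $L^2$ norm, and the solutions below the gap have an Uhlenbeck compactification. A torus acts by rotating the spinors, and its fixed points are triples of Seiberg--Witten solutions together with ideal points. Equivariant integrals are polynomials, so the poles in the localisation formula must cancel. We arrange that the triples which come with ideal points are null-homologous, and so no gluing theory is needed.

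For $X$ of elliptic type, the resulting relations are differential equations for a generating function of the families Seiberg--Witten invariants. If some tautological class were not nilpotent, these equations would force the ordinary Seiberg--Witten series of $X$ to have singularities. This is impossible, because there are only finitely many basic classes.

Several ingredients have precedents. Equations of this kind were considered by Bradlow and Garc\'ia-Prada \cite{bg}, and the large perturbation is known in physics as Higgs branch localisation \cite{pp}. Localisation on non-abelian monopole moduli spaces is due to Pidstrigach--Tyurin \cite{pt} and Feehan--Leness \cite{fl}; Lemma \ref{lem:null} plays the part of the multiplicity conjecture in their programme. On a projective surface our moduli spaces correspond to Quot schemes, whose virtual integrals were reduced to products of Seiberg--Witten invariants in \cite{op,lim}. For a single manifold, a proof of the simple type conjecture has recently been announced \cite{st}. We do not use it, as simple type is classical for the examples above.

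\subsection{Outline of paper}

Section \ref{sec:families} sets up the Seiberg--Witten classes of a family. Section \ref{sec:monopoles} contains all of the analysis, and later sections use only its conclusion, Theorem \ref{thm:relation}. In \S\ref{sec:support} we restrict the spin$^c$ structures which can have non-zero families invariants. In \S\ref{sec:rings} we find relations in $H^4(E;\Q)$ and prove Theorem \ref{thm:canonical}. Theorems \ref{thm:main} and \ref{thm:exotic} are proved in \S\ref{sec:taut} and \S\ref{sec:exotic}.

\section{Families and their Seiberg--Witten classes}\label{sec:families}

From now on $X$ has $b^+>1$, simple type and at least one basic class. Then $b^+$ is odd, so $\chi_h=(1+b^+)/2$ is an integer and $\chi_h\ge2$. Cohomology is rational unless stated otherwise. Let $Diff_0(X)$ be the group of diffeomorphisms acting trivially on $H^2(X;\Z)$. We write $\hat A=\hat A(T(E/B))$ and
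\[
\epsilon^2=(p_1+2e)/4 .
\]
Only even functions of $\epsilon$ will occur.

A family $E\to B$ is \emph{admissible} if $B$ is closed, connected and oriented, the structure group is $Diff_0(X)$, and $E$ is given a section with a complex structure on its normal bundle. A $Diff_0(X)$-family over such a base becomes admissible after pullback to the twistor space of $T(E/B)$. This pullback is injective on cohomology, because $X$ and $S^2$ have non-zero Euler characteristic. By Thom's theorem, admissible families therefore detect $H^*(BDiff_0(X))$, as in \cite[\S1]{bar}.

Let $E$ be admissible. The section splits $H^2(E)$ as $H^2(B)\oplus H^2(X)$, with any coefficients. So $T(E/B)$ is spin$^c$, and each $x\in H^2(X)$ has a unique lift $\tilde x$ which vanishes on the section. The lift is integral if $x$ is. By Leray--Hirsch, $H^{ev}(E)$ is free over $H^{ev}(B)$ on $1$, $e$ and the lifts of a basis of $H^2(X)$. We have
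\begin{equation}\label{eq:classical}
\int_{E/B}ey=\Tr(y),\qquad \int_{E/B}\cosh(\epsilon)\hat A=\chi_h .
\end{equation}
Here $\Tr(y)$ is the trace of multiplication by $y\in H^{ev}(E)$, and the first formula is \cite[Lemma 2.3]{rw}. The second is the families index theorem for $d^*+d^+$, since the bundle $H^+$ is trivial.

Choose a fibrewise metric and a class $h\in H^2(X;\mathbb R)$ with $h^2>0$. On each fibre, let $\omega\ne0$ be the self-dual harmonic part of $h$. For characteristic $c$, let $\mathcal B_c\to B$ be the bundle of irreducible Seiberg--Witten configurations modulo gauge. Its fibres are homotopy equivalent to $\CP^\infty$. Half the first Chern class of the universal spinor bundle on $\mathcal B_c\times_BE$ has the form
\[
w=\tilde c/2+u,\qquad u\in H^2(\mathcal B_c),
\]
and $H^*(\mathcal B_c)=H^*(B)[u]$. Perturb the equations by $r\omega$, with $r\gg0$. Pushing forward from the families moduli space gives the families Seiberg--Witten invariant \cite{ll,bk}. It is an $H^*(B)$-linear map of degree $-2d(c)$,
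\[
\langle\,\cdot\,\rangle_c:H^*(B)[u]\to H^*(B),
\]
compatible with pullback. It does not depend on $h$, because the positive cone is connected. Charge conjugation therefore gives
\begin{equation}\label{eq:conj}
\langle(-u)^m\rangle_{-c}=(-1)^{\chi_h}\langle u^m\rangle_c\qquad\text{if } d(c)=0.
\end{equation}

\begin{lemma}\label{lem:finite}
For a given admissible family, $\langle\,\cdot\,\rangle_c=0$ for all but finitely many $c$.
\end{lemma}
\begin{proof}
We may assume that $2d(c)\ge-\dim B$. If such a class $c$ is large, then its self-dual part is uniformly large over $B$, and $c$ lies within a bounded distance of a class $h$ of positive square. So the unperturbed equations lie in the chamber defined by $\pm h$. They have no solutions, by the usual bound on the self-dual curvature.
\end{proof}

The \emph{order} of $c$ is the least $k$ such that $\langle\,\cdot\,\rangle_c$ takes a non-zero value in $H^{2k}(B)$, or $\infty$ if there is none. The classes of order zero are the basic classes. Orders do not decrease under pullback. If $c$ has order $k$, then it still has order $k$ on the pullback to some closed connected oriented $2k$-manifold.

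For a triple $\bc=(c_1,c_2,c_3)$, let $\mathcal B_{\bc}$ be the fibre product of the $\mathcal B_{c_j}$. Let $\langle\,\cdot\,\rangle_{\bc}$ be the product of the three maps above, defined on $H^*(\mathcal B_\bc)=H^*(B)[u_1,u_2,u_3]$. We call $\bc$ \emph{null} if this product is zero. The orders of the entries of a non-null triple add up to at most $\frac12\dim B$.

\section{Families of $U(3)$ monopoles}\label{sec:monopoles}

Fix an admissible family and classes $\Lambda,\xi_1,\xi_2,\xi_3\in H^2(X;\Z)$. The \emph{height} of a triple $\bc$ is
\[
\sum_j\big(d(c_j)+\tfrac12\xi_j\cdot c_j\big).
\]
Let $z_1,z_2,z_3$ be variables, and put $z_{ij}=z_i-z_j$ and $\xi_{ij}=\xi_i-\xi_j$. Define rational $K$-theory classes $N_{ij}$ on $\mathcal B_\bc$, and series $R_{ij}$, by
\begin{align}
ch(N_{ij})&=\int_{E/B}\ee^{\tilde\xi_{ij}}\big(2\cosh(\epsilon)\,\ee^{w_i-w_j}-\ee^{w_i}-\ee^{-w_j}\big)\hat A,\label{eq:N}\\
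R_{ij}&=\sum_{n\ge0}c_n(N_{ij})\,z_{ij}^{\operatorname{rk}N_{ij}-n}.\notag
\end{align}
Note that $N_{ji}$ is dual to $N_{ij}$, so $R_{ji}=\pm R_{ij}$.

\begin{theorem}\label{thm:relation}
Among the non-null triples with $c_1+c_2+c_3=\Lambda$, let $\mathcal S$ be the set of those of greatest height. There are signs $\varepsilon(\bc)$ such that, for every $n\ge0$,
\begin{equation}\label{eq:relation}
\sum_{\bc\in\mathcal S}\varepsilon(\bc)\big\langle(u_1+u_2+u_3)^nR_{12}R_{13}R_{23}\big\rangle_\bc
\end{equation}
is a polynomial in $z_1,z_2,z_3$. If $X$ is of elliptic type and each $\xi_j$ lies in $U^\perp$, then all triples with entries in $U$ have the same sign.
\end{theorem}

The proof occupies the rest of this section. We use $L^p_1$ configurations, with $p>4$, in local trivialisations of the family. All solutions will be smooth, so as usual the resulting charts on solution spaces are compatible.

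\subsection{A compact part of the moduli space}

Fix spinor bundles $S^\pm$ on $E$ with a spin$^c$ connection. Fix line bundles $W_j$ with connections and with $c_1(W_j)=\tilde\xi_j$. The torus $T=(S^1)^3$ acts on $W=W_1\oplus W_2\oplus W_3$ with weights $z_1,z_2,z_3$.

A triple $\bc$ determines line bundles $L_j$ with $c_1(S^+\otimes L_j)|_X=c_j$. Let $V=\bigoplus L_j\otimes W_j$ for one triple in $\mathcal S$. Let $V_\ell$ denote the rank $3$ bundle on a fibre with Chern classes $c_1(V)$ and $c_2(V)-\ell$. For any triple with sum $\Lambda$, the bundle $\bigoplus L_j\otimes W_j$ is $V_\ell$, where $\ell=\ell(\bc)$ is the height of $\bc$ minus the height of $\mathcal S$. So triples with $\ell(\bc)>0$ are null.

A configuration on a fibre consists of a unitary connection $A$ on $V_\ell$ and a section $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ of $S^+\otimes Hom(W,V_\ell)$. The equations are
\begin{equation}\label{eq:monopole}
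D_A\Phi=0,\qquad F_A^+=\mu(\Phi)-r\,\omega\otimes1 .
\end{equation}
The second is an equation between Hermitian endomorphisms of $S^+\otimes V_\ell$. In it, $\omega$ stands for Clifford multiplication by $i\omega$, and $\mu(\Phi)$ is the part of $\Phi\Phi^*$ which is trace-free on $S^+$.

A configuration is \emph{irreducible} if no proper parallel subbundle of $V_\ell$ contains the values of $\Phi$. Its stabiliser is then trivial. It is \emph{split} if there is a parallel splitting $V_\ell=\bigoplus L_j\otimes W_j$ with $\Phi_j\in\Gamma(S^+\otimes L_j)$. On split configurations, \eqref{eq:monopole} consists of three sets of Seiberg--Witten equations, each perturbed by $r\omega$ plus a fixed form.

\begin{lemma}\label{lem:gap}
There are constants $C_0,C_1$ such that the following hold for all large $r$, on all fibres and for all $\ell$. The norms are $L^2$ norms.
\begin{itemize}
\item[(1)] No solution has $\|\Phi\|^2=C_0r$.
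\item[(2)] A solution with $\|\Phi\|^2<C_0r$ is irreducible, has every $\Phi_j\neq0$, and satisfies $\|F_A^+\|^2\le C_1r$.
\item[(3)] Every split solution has $\|\Phi\|^2<C_0r$.
\end{itemize}
\end{lemma}
\begin{proof}
The Weitzenb\"ock formula gives $\|\nabla_A\Phi\|^2+\int\langle F_A^+,\mu(\Phi)\rangle\le C\|\Phi\|^2$. Since $\omega$ is closed, $\int\langle F_A^+,\omega\otimes1\rangle$ is a fixed multiple of $c_1(V)\cdot[\omega]$. Hence
\begin{equation}\label{eq:energy}
\|\nabla_A\Phi\|^2+\|\mu(\Phi)-r\omega\otimes1\|^2\le C(r+\|\Phi\|^2).
\end{equation}
For a split configuration, $|\Phi|^2\le C|\mu(\Phi)|$. So \eqref{eq:energy} gives (3) if $C_0$ is large. It also gives the curvature bound in (2).

Take a sequence of solutions with $r\to\infty$ for which $\Psi=\Phi/\sqrt r$ is bounded in $L^2$. By \eqref{eq:energy} and Kato's inequality, $|\Psi|$ is bounded in $L^2_1$ and $\|\mu(\Psi)-\omega\otimes1\|\to0$. After passing to a subsequence, the base points converge, $|\Psi|$ converges in $L^2$, and $|\mu(\Psi)-\omega\otimes1|\to0$ almost everywhere.

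By unique continuation, $\omega$ is non-zero almost everywhere on the limiting fibre. At a point where its eigenvalues are $\pm\lambda\ne0$, write $\Psi=(\alpha,\beta)$ in an eigenbasis, with $\alpha,\beta\in Hom(W,V_\ell)$. Then
\[
\alpha\alpha^*-\beta\beta^*\to2\lambda,\qquad \alpha\beta^*\to0 .
\]
Since $\alpha$ is a square matrix, the first limit shows that it is eventually invertible, with bounded inverse. The second then gives $\beta\to0$, so $|\Psi|^2\to6\lambda$. Thus $\|\Psi\|^2\to6\int\lambda$. This proves (1) if $C_0$ exceeds $6\int\lambda$ on every fibre. The invertibility of $\alpha$ at one point proves the rest of (2).
\end{proof}

Let $M_\bc$ be the space of split solutions belonging to a triple $\bc$ with $\ell(\bc)\ge0$. Suppose that it is non-empty. Then the self-dual parts of the $c_j$ are $O(\sqrt r)$ by Lemma \ref{lem:gap}. As $\sum(c_j+2\xi_j)^2$ is bounded below, the $c_j$ themselves are $O(\sqrt r)$. So for large $r$, all three sets of Seiberg--Witten equations lie in the chamber of \S\ref{sec:families}, over the whole of $B$.

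Fix such an $r$, large enough that this also holds for the triples in $\mathcal S$. Then only finitely many $M_\bc$ are non-empty. Each is compact, and its virtual fundamental class in $\mathcal B_\bc$ represents $\int_B\langle\,\cdot\,\rangle_\bc$.

\subsection{Perturbations}

We need perturbations which are continuous under bubbling. The following are a variant of holonomy perturbations \cite{kro}. Let $G_A=(1+\nabla_A^*\nabla_A)^{-1}$, acting on sections of $V_\ell$. A \emph{test section} of weight $j$ is an expression
\[
s(A,\Phi)=G_Af_1G_Af_2\cdots f_kG_A\,\psi\Big(\Phi\big/\sqrt{1+|\Phi|^2}\Big),
\]
where the $f_i$ are smooth functions on $E$ and $\psi$ is a smooth section of $(S^+)^*\otimes W_j$.

\begin{lemma}\label{lem:test}
\begin{itemize}
\item[(1)] Each test section is bounded in $C^0$, uniformly in $(A,\Phi)$.
\item[(2)] Suppose that configurations converge weakly in $L^p_{1,loc}$, away from a finite set, to a configuration on some $V_\ell$. Then their test sections converge locally uniformly away from that set.
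\item[(3)] At a smooth irreducible configuration, the test sections span every fibre of $V_\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\|G_As\|_{C^0}\le\|s\|_{C^0}$ by the maximum principle, which gives (1).

We also have $\|\nabla_AG_As\|\le\|s\|$. Suppose that $s_n\to s$ boundedly, and locally uniformly off the finite set. By local elliptic estimates, a subsequence of $G_{A_n}s_n$ converges there to a bounded $L^2_1$ solution of $(1+\nabla_A^*\nabla_A)t=s$. Points have zero capacity, so this equation holds weakly on all of $X$, and $t=G_As$. Now (2) follows by induction.

For (3), consider the $L^2$ closure of the span of the sections $fs$, with $f$ smooth and $s$ a test section. The orthogonal projection onto it commutes with functions and with $G_A$. So it is a bundle endomorphism which preserves smooth sections and commutes with every $[\nabla_A^*\nabla_A,f]$. Hence it is parallel. Its image contains the values of $\Phi$, so it is the identity. The test sections $G_A^2(fs)$ therefore span a dense subspace of $C^0$.
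\end{proof}

A \emph{perturbation} adds to the two equations \eqref{eq:monopole} finite sums of terms
\[
\theta\otimes s\qquad\text{and}\qquad\eta\otimes(ss'^*+s's^*)
\]
respectively. Here $s,s'$ are test sections, and $\theta,\eta$ are smooth sections of $S^-\otimes W^*$ and $i\Lambda^+$ over $E$. Perturbations are gauge-equivariant and smooth, with compact derivative. They are defined for all $\ell$ at once, and each lies in a finite-dimensional representation of $T$. By Lemma \ref{lem:test}(3), they take every smooth value at a smooth irreducible configuration. If the configuration is also split, the $T$-invariant perturbations take every smooth diagonal value.

An \emph{ideal solution} is a gauge class of solutions on some $V_\ell$, $\ell\ge0$, together with a multiset of $\ell$ points of the fibre. Ideal solutions carry the Uhlenbeck topology \cite[\S4.4]{dk}, in which we also require $|\Phi|$ to converge in $L^2$.

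\begin{lemma}\label{lem:compact}
Given a convergent sequence of perturbations, any corresponding sequence of ideal solutions with $\|\Phi\|$ bounded has a convergent subsequence.
\end{lemma}
\begin{proof}
Put $v=\sqrt{1+|\Phi|^2}$ and pair the Weitzenb\"ock formula with $v^{2q}\Phi$. The term $\langle\mu(\Phi)\Phi,\Phi\rangle$ is non-negative, while $D_A\Phi$ and $F_A^+-\mu(\Phi)$ are bounded in $C^0$. We obtain
\[
\int v^{2q}|dv|^2\le C(q+1)^2\int v^{2q+2}.
\]
Moser iteration bounds $\Phi$, and hence $F_A^+$, in $C^0$. This bounds the energy and $\ell$.

We now use Uhlenbeck's compactness and removable singularity theorems for connections with bounded self-dual curvature \cite{uhl}, \cite[\S3]{kro}. Modulo gauge, a subsequence converges weakly in $L^p_{1,loc}$ off a finite set, the limit extends over $X$, and a positive integer amount of charge is lost at each point of concentration. The Dirac equation gives the same convergence for $\Phi$. The limiting spinor is bounded, with bounded $D_A\Phi$, so it also extends in $L^p_1$. By Lemma \ref{lem:test}(2) the limit solves the limiting equations. Elliptic regularity gives smoothness and strong convergence.
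\end{proof}

Let $\mathcal M$ be the space of unperturbed ideal solutions with $\|\Phi\|^2<C_0r$. It is compact by Lemmas \ref{lem:gap} and \ref{lem:compact}.

Let $P$ be a finite-dimensional $T$-invariant space of perturbations. Let $\cN$ be the space of pairs consisting of $p\in P$ and an irreducible ideal solution for $p$, with the closed set $\{p=0,\ \|\Phi\|^2\ge C_0r\}$ removed. Irreducibility is an open condition by Lemma \ref{lem:test}. So $\cN$ is a locally compact metrisable $T$-space, and $\mathcal M$ is the zero set of $\cN\to P$. Let $\cN^\circ\subset\cN$ be the open set where $\ell=0$ and the linearised equations, including the directions in $P$, are surjective. It is a manifold.

We orient $\cN^\circ$ as in \cite{don}. Choose an almost complex structure on $X$ whose first Chern class is basic. It deforms $d_A^*+d_A^+$ to a complex linear Dolbeault operator on $End(V)$, and so orients the determinant line over all configurations on a fibre. Loops in $B$ preserve this orientation. Indeed, along a family of split connections the determinant line is $\det(H^+)^{\otimes3}$ up to complex factors, and $H^+$ is trivial.

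\subsection{Localisation}

We write $H^*_{T,c}$ for equivariant \v Cech cohomology with compact supports. It is a module over $\Q[z]=\Q[z_1,z_2,z_3]$. The next lemma is the reason for using rank three, as its dimension count fails in rank two.

\begin{lemma}\label{lem:integrate}
Let $\beta\in H^*_{T,c}(\cN^\circ)$ and $q\in\Q[z]$ be homogeneous. If the image of $\beta$ in $H^*_{T,c}(\cN)$ is divisible by $q$, then so is $\int_{\cN^\circ}\beta\in\Q[z]$.
\end{lemma}
\begin{proof}
Put $\cN_m=\cN\times_T(S^{2m+1})^3$. This is a moduli space of the same kind over $B\times(\CP^m)^3$, with the $W_j$ twisted by Hopf bundles and $P$ replaced by a vector bundle. Let $D=\dim\cN_m^\circ$. We claim that a class in $H^D_c(\cN_m^\circ)$ which vanishes in $H_c^D(\cN_m)$ has integral zero.

No equivariance is involved in this claim. Apply the Sard--Smale theorem to a Banach space of rapidly convergent series of perturbations over the larger base. This gives additional perturbations $p_i\to0$ for which all irreducible solutions, on every $V_\ell$, are regular. Let $\cN_{m,i}$ be the corresponding spaces of irreducible ideal solutions.

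Passing from $V$ to $V_\ell$ lowers the index of $d_A^*+d_A^+$ by $12\ell$ and raises the real index of $D_A$ by $6\ell$. The ideal points contribute $4\ell$ parameters. So the $\ell$-th level of $\cN_{m,i}$ has dimension at most $D-2\ell$. Hence integration over the oriented top level is defined on $H_c^D(\cN_{m,i})$.

By Lemma \ref{lem:compact}, the $\cN_{m,i}$ together with $\cN_m$ form a locally compact space. Our class is a combination of point classes at regular points. By the implicit function theorem it extends to the $\cN_{m,i}$ with $i$ large, with the same integral. By continuity of \v Cech cohomology, the extension vanishes on $\cN_{m,i}$ for large $i$. This proves the claim.

So integration extends to a linear functional on $H^D_c(\cN_m)$. By Poincar\'e duality in $(\CP^m)^3$, this functional defines a $\Q[z]$-linear map
\[
H_c^*(\cN_m)\to\Q[z]/(z_1^{m+1},z_2^{m+1},z_3^{m+1})
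\]
which extends $\int_{\cN^\circ}$. Take $m$ large.
\end{proof}

Let $Z_\bc\subset\mathcal B_\bc\times P^T$ be the space of irreducible split solutions with invariant perturbation. Let $Z^\circ_\bc$ be its regular part, for the diagonal equations. If $P$ is large enough then $M_\bc\subset Z_\bc^\circ$. The Thom class of $P^T$ then pulls back to a class in $H_c^*(Z_\bc^\circ)$ which is Poincar\'e dual to the virtual class of $M_\bc$.

\begin{lemma}\label{lem:null}
If $\bc$ is null, then this class is zero for all sufficiently large $P$.
\end{lemma}
\begin{proof}
Represent the virtual class by a cycle in $Z_\bc^\circ$. Since $\bc$ is null, the image of this cycle in $\mathcal B_\bc$ bounds a rational chain, which we may take to consist of smooth configurations. Finitely many test sections span all the fibres along this chain.

The invariant perturbations for which a given configuration is a solution form an affine space. So a partition of unity extends the perturbation given on the boundary to a continuous family $p(y)$, such that each point $y$ of the chain is a solution for $p(y)$.

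Enlarge $P^T$ so that it spans the cokernels of the linearised equations at all $(y,p(y))$. Approximate $p(y)$, relative to the boundary, by a family lying in a finite-dimensional space, and add that space to $P^T$. If the approximation is close enough, the implicit function theorem corrects the chain to one in $Z_\bc^\circ$ with the same boundary. It remains such a chain when $P$ is enlarged further.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relation}]
Choose $P$ so large that $M_\bc\subset\cN^\circ$ whenever $\ell(\bc)=0$, and that Lemma \ref{lem:null} applies whenever $\ell(\bc)>0$. Since $\mathcal M$ is compact, the Thom class of $P$ pulls back to a class $\Theta\in H^*_{T,c}(\cN)$.

At a fixed point of $\cN$, the torus acts on $V_\ell$ by parallel automorphisms, and $\Phi_j$ takes values in the subbundle of weight $z_j$. By irreducibility there are no other weights. The ranks of these subbundles are locally constant on $\cN^T$, by Lemma \ref{lem:test}. On $\mathcal M^T$ they all equal one, by Lemma \ref{lem:gap}(2). Abelian connections do not bubble. So $\cN^T$ is the disjoint union of the open and closed sets
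\[
Z_\bc\times_BSym^{\ell(\bc)}(E/B)
\]
and a set which misses $\mathcal M$. The restriction of $\Theta$ to the last set is zero. So is its restriction to each piece with $\ell(\bc)>0$, by Lemma \ref{lem:null} and properness of the projection to $Z_\bc$.

The connections on $\det V_\ell\cong\det V$ do not bubble either. So the universal determinant line, restricted to the section, is an equivariant line bundle on all of $\cN$. On $Z_\bc$ its Chern class is $\sum(u_j+z_j)$ plus a fixed class from $B$. Hence, given $n$ and a homogeneous $b\in H^*(B)$, there is a class $\gamma\in H_T^*(\cN)$ which restricts to $b(u_1+u_2+u_3)^n$.

By the localisation theorem \cite{ap}, restriction to the fixed set has torsion kernel and cokernel on $H^*_{T,c}$. The restriction of $\gamma\Theta$ to $(\cN^\circ)^T$ has compact support. So there are $q\ne0$ and $\beta\in H^*_{T,c}(\cN^\circ)$ such that $\beta$ and $q\gamma\Theta$ agree on $(\cN^\circ)^T$. They then agree on all of $\cN^T$. After multiplying both by a further polynomial, they agree in $H^*_{T,c}(\cN)$. Lemma \ref{lem:integrate} and the integration formula \cite{ab} show that
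\[
\frac1q\int_{\cN^\circ}\beta=\sum_{\ell(\bc)=0}\pm\int_Bb\,\Big\langle\frac{(u_1+u_2+u_3)^n}{e_T(\nu_\bc)}\Big\rangle_\bc
\]
is a polynomial. Here $\nu_\bc$ is the index of the off-diagonal part of the linearised equations; the Euler class of $P/P^T$ has cancelled against the same factor in $\Theta$. Null triples contribute zero.

For $i<j$, three terms occur in $\nu_\bc$. The off-diagonal connection components have Chern character $-\int\ee^{z_{ij}+\tilde\xi_{ij}+w_i-w_j}\,2\cosh(\epsilon)\hat A$. The two off-diagonal spinors have Chern characters $\int\ee^{z_{ij}+\tilde\xi_{ij}+w_i}\hat A$ and $\int\ee^{-z_{ij}-\tilde\xi_{ij}+w_j}\hat A$. Dualising the last gives $1/e_T(\nu_\bc)=\pm R_{12}R_{13}R_{23}$. Since $b$ is arbitrary, \eqref{eq:relation} is a polynomial.

Up to a common factor, the sign has two contributions from each pair $i<j$. One is the parity of the Dirac index which was dualised. The other is the parity of the Dolbeault index on $Hom(L_i\otimes W_i,L_j\otimes W_j)$, whose complex structure we have reversed. Suppose that all $c_j$ lie in $U$ and all $\xi_j$ lie in $U^\perp$. The almost complex structure has $c_1\in U$, so both indices equal $\chi_h+\xi_{ij}^2/2$. This is independent of $\bc$.
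\end{proof}

\section{Constraints on the Seiberg--Witten classes}\label{sec:support}

A family can have non-zero invariants in many spin$^c$ structures which are not basic. We need restrictions on these which do not depend on the family.

\begin{lemma}\label{lem:extra}
Let $\dim B=2k>0$, let $K$ be a basic class, and let $c=K+2\delta$ have order $k$. Call a triple \emph{extra} if it is non-null, has sum $c+2K$, and is not a permutation of $(c,K,K)$.
\begin{itemize}
\item[(a)] If $K\cdot\delta>0$, there is an extra triple.
\item[(b)] If $K\cdot\delta=0$, $d(c)\ge0$ and $K\notin\Q\delta$, there is an extra triple.
\item[(c)] If $K\cdot\delta=0$, $d(c)\ge0$ and $k\ge2$, there is an extra triple with $\sum d(c_j)\ge d(c)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $d=d(c)=\frac12\delta\cdot(\delta+K)$, $m=d+k$ and $a(x)=\chi_h+\frac12x\cdot(x-K)$. Then
\[
a(\xi+\delta)-a(\xi)=d+(\xi-K)\cdot\delta .
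\]
Consider the permutation with $c$ in position $i$. Its height is $\xi_i\cdot\delta$ plus a constant. For degree reasons, its functional vanishes on $H^{>0}(B)$ and on all monomials except $u_i^m$. So only the ranks of the three terms in \eqref{eq:N} matter. Up to a sign independent of $n$, its contribution to \eqref{eq:relation} is $SW(K)^2\langle u^m\rangle_c\ne0$ times the coefficient of $u^{m-n}$ in
\[
\prod_{j\ne i}(z_{ij}+u)^{a(\xi_{ij}+\delta)}\,z_{ij}^{-a(\xi_{ij})}.
\]
In each case we suppose that the conclusion fails, and take $(\xi_1,\xi_2,\xi_3)=(\xi,0,0)$. Note that $\delta^\perp$ is not isotropic, since $b_2\ge3$.

(a) Take $n=0$ and $\xi\in K+\delta^\perp$. Then $\mathcal S=\{(c,K,K)\}$. Its contribution is a Laurent polynomial in $z_{12},z_{13}$ containing the term $\binom{a(\xi+\delta)}{m}z_{12}^{-k}z_{13}^d$. We can choose $\xi$ so that $|a(\xi+\delta)|$ is large. The coefficient is then non-zero, contradicting Theorem \ref{thm:relation}.

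(b) Take $n=0$ and $\xi\in\delta^\perp$. Then $\mathcal S$ consists of the three permutations. The third has no pole along $z_{12}=0$. The leading poles of the other two are
\[
\pm\binom{a(\delta+\xi)}{m}z_{12}^{-k}z_{13}^d\qquad\text{and}\qquad\pm\binom{a(\delta-\xi)}{m}z_{21}^{-k}z_{23}^d .
\]
Let $\xi$ be a large multiple of a class with $\xi^2\neq0$ and $\xi\cdot K\ne0$. Then $a(\delta\pm\xi)$ are distinct, large and of the same sign. Since $m\ge1$, the poles cannot cancel.

(c) Take $\xi=0$. Again $\mathcal S$ consists of the three permutations. Take $n=k-j$ with $j=1$ or $2$. The leading poles along $z_{12}=0$ are $\binom{\chi_h+d}{d+j}$ times $\pm z_{12}^{-j}z_{13}^d$ and $\pm z_{21}^{-j}z_{23}^d$. The binomial coefficient is non-zero because $\chi_h\ge2$. The signs do not depend on $j$, so the poles cannot cancel for both values of $j$.
\end{proof}

\begin{proposition}\label{prop:ellsupport}
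Let $X$ be of elliptic type, and let $c$ have finite order in an admissible family. Then
\begin{itemize}
\item[(1)] $c\in U^\perp$;
\item[(2)] if $d(c)\ge0$, then $c\in U$.
\end{itemize}
\end{proposition}
\begin{proof}
We prove the statements in turn, with the same preparation. Among all admissible families, take a counterexample $c$ of least order $k$. Then $k\ge1$, and we may assume that $\dim B=2k$. Every class of finite order in $c+U$ is also a counterexample.

Let $K$ be a vertex of the convex hull of the basic classes. In case (1), choose it with $K\cdot c>0$; this is possible because the hull is symmetric and spans $U$. Let $\lambda$ be a linear function on $H^2(X)$ whose maximum on the hull is attained only at $K$. Replace $c$ by a class of finite order in $c+U$ on which $\lambda$ is greatest.

By these choices, no extra triple has two basic entries. Hence no extra triple has a counterexample as an entry, since that entry would have order $k$ and the other two would be basic.

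(1) Every triple with sum $c+2K$ has an entry outside $U^\perp$. So there is no extra triple, contradicting Lemma \ref{lem:extra}(a).

(2) Here $K\cdot\delta=0$, $\delta\notin U$ and $0\ne K\in U$. If $k=1$, every non-null triple has two basic entries. So there is no extra triple, contradicting Lemma \ref{lem:extra}(b). If $k\ge2$, there is an extra triple with $\sum d(c_j)\ge0$. Its entries do not all lie in $U$, and those in $U$ have $d=0$. So one of its entries is a counterexample, which is impossible.
\end{proof}

\begin{proposition}\label{prop:gensupport}
Let $X$ be of general type, and let $c$ have finite order in an admissible family. Then $K\cdot c\le K^2$. If equality holds and $c$ has order one, then $d(c)<0$.
\end{proposition}
\begin{proof}
Take a counterexample to the inequality of least order $k$, with $\dim B=2k$. Choose it with $K\cdot c$ greatest for this family. A non-null triple with sum $c+2K$ has an entry violating the inequality, so its other entries are basic. By maximality both equal $K$. This contradicts Lemma \ref{lem:extra}(a).

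For the second statement we may assume that $\dim B=2$. A non-null triple with sum $c+2K$ has $K\cdot c_j=K^2$ for all $j$. Two of its entries are basic, so they equal $K$. There is thus no extra triple. Since $K^2>0$ we have $K\notin\Q\delta$, and Lemma \ref{lem:extra}(b) gives $d(c)<0$.
\end{proof}

\section{Cohomology rings of families}\label{sec:rings}

Suppose that in Theorem \ref{thm:relation} the signs are equal and every $N_{ij}$ has rank zero. Then \eqref{eq:relation} is a polynomial both in the $z_j$ and in the $z_{ij}^{-1}$, so it equals its constant term. Letting $z_3\to\infty$ gives
\begin{equation}\label{eq:two}
\sum_{\bc\in\mathcal S}\big\langle(u_1+u_2+u_3)^n(R_{12}-1)\big\rangle_\bc=0 .
\end{equation}
By \eqref{eq:N}, the rank of $N_{ij}$ is $\delta\cdot(\delta+\xi_{ij})-d(c_i)-d(c_j)$, where $2\delta=c_i-c_j$. So \eqref{eq:two} holds if $\mathcal S=\{(K,K,K)\}$ with $K$ basic. It also holds if $\mathcal S\subset U^3$ and the $\xi_j$ lie in $U^\perp$. From now on we take $(\xi_1,\xi_2,\xi_3)=(\xi,0,0)$.

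\begin{proof}[Proof of Theorem \ref{thm:canonical}]
First let $E$ be admissible. Put
\[
K_E=\tilde K+2\langle u\rangle_K/SW(K),\qquad \Delta=\epsilon^2-K_E^2/4 .
\]
These classes are compatible with pullback. We have $w=K_E/2+v$ with $\langle v\rangle_K=0$, and $\int_{E/B}\Delta=0$. For the triple $(K,K,K)$, the part of $ch(N_{12})$ which does not involve $v_1$ or $v_2$ is
\begin{equation}\label{eq:vacuum}
\int_{E/B}\ee^{\tilde\xi}\,\Delta\Big(1+\frac{\epsilon^2+K_E^2/4}{12}+\cdots\Big)\hat A .
\end{equation}

Consider any other non-null triple with sum $3K$. By Proposition \ref{prop:gensupport} it has $K\cdot c_j=K^2$ for all $j$. At least two of its entries differ from $K$, and these have positive order.

If $\dim B=2$, there is no such triple. So \eqref{eq:two} holds for every $\xi$, and its coefficient of $z_{12}^{-1}$ gives $\int_{E/B}\tilde\xi\Delta=0$. Surfaces detect $H^2$, so the same identity holds over every base. By Leray--Hirsch, $\Delta$ is pulled back from $H^4(B)$.

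To show that $\Delta=0$, we may assume that $\dim B=4$. Any other non-null triple with sum $3K$ now consists of $K$ and two classes of order one. These two have $d<0$ by Proposition \ref{prop:gensupport}. So $\mathcal S=\{(K,K,K)\}$ whenever $\xi=jK$ with $j\in\Z$.

The three terms of \eqref{eq:N} then have ranks $a_++a_-$, $a_+$ and $a_-$, where $a_\pm=\chi_h+\frac12j(j\pm1)K^2$. Terms which are linear in $v_1$ or in $v_2$ contribute nothing to \eqref{eq:two}. Using \eqref{eq:vacuum}, the coefficient of $z_{12}^{-2}$ gives
\[
\left[\binom{a_+}2+\binom{a_-}2\right]\frac{\langle v^2\rangle_K}{SW(K)}=\Big(\frac{j^2K^2}2+\frac{\chi(X)}{12}\Big)\Delta .
\]
The bracket has degree four in $j$. Hence $\langle v^2\rangle_K=0$, and then $\Delta=0$.

For a general $E$, pull back to the twistor space. This is injective on the cohomology of $B$ and of $E$, so $K$ has a rational lift $K_0\in H^2(E)$. If $K_0+b$ has square $p_1+2e$, then
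\[
2K^2\,b=\int_{E/B}K_0(p_1+2e-K_0^2).
\]
This shows that $K_E$ is unique and that it descends to $E$.
\end{proof}

\begin{proposition}\label{prop:subalgebra}
Let $X$ be of elliptic type and let $E$ be admissible. The $H^{ev}(B)$-submodule of $H^{ev}(E)$ spanned by $1$ and the $\tilde x$ with $x\in U$ is a subalgebra, and it contains $\epsilon^2$.
\end{proposition}
\begin{proof}
The classes $\epsilon^2$ and $\tilde x\tilde y$, for $x,y\in U$, have fibre integral zero. By Leray--Hirsch, it suffices to show that
\[
q_0=\int_{E/B}\tilde\xi\epsilon^2\qquad\text{and}\qquad q(x,y)=\int_{E/B}\tilde\xi\tilde x\tilde y
\]
vanish for all integral $\xi\in U^\perp$. We may assume that $\dim B=2$ and regard these as rational numbers.

A non-null triple has two basic entries. So if its sum lies in $U$, all its entries lie in $U$. Such triples with a given sum have equal heights, and \eqref{eq:two} applies. Write $c_j=2y_j$. The part of $c_1(N_{12})$ which is symmetric in $w_1,w_2$ is
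\[
\int_{E/B}\tilde\xi\Big(\epsilon^2+(w_1-w_2)^2-\frac{w_1^2+w_2^2}2\Big)=q_0+\frac{q(y_1,y_1)+q(y_2,y_2)}2-2q(y_1,y_2).
\]
Let $f=\sum SW(c)t^{c/2}$, in the group ring of $U$. Let $\square$ be the second order operator $t^y\mapsto q(y,y)t^y$. Sum the coefficient of $z_{12}^{-1}$ in \eqref{eq:two} over $\Lambda\in U$ with weights $t^{\Lambda/2}$, and divide by $f$. The result is $q_0f^2+f\,\square f-2q(\nabla f,\nabla f)=0$, where $\nabla t^y=y\,t^y$. Equivalently,
\[
\square(1/f)=q_0/f .
\]

Expand $1/f$ as a series at a vertex $y$ of the Newton polytope of $f$. Let $x$ be the direction of an edge at $y$. The reciprocal of a non-constant polynomial is not a polynomial, so infinitely many exponents $-y+jx$ occur. Each satisfies $q(-y+jx,-y+jx)=q_0$. Hence $q(y,x)=0$ and $q_0=q(y,y)$. The polytope is symmetric and spans $U$, so the edges at $y$ span $U$, as do the vertices. Therefore $q=0$ and $q_0=0$.
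\end{proof}

\section{Tautological classes}\label{sec:taut}

\subsection{Passing to complex numbers}\label{sec:special}

Suppose that a homogeneous class $\kappa\in R^*(X)$ is not nilpotent. The quotient $Diff(X)/Diff_0(X)$ is a subgroup of $GL(b_2,\Z)$, so it has finite rational cohomological dimension. By the Serre spectral sequence, the kernel of restriction to $BDiff_0(X)$ is a nilpotent ideal. So there are admissible families $E_i\to B_i$ with $\kappa^i\ne0$.

Thus $\kappa$ is not nilpotent in $\prod_iH^{ev}(B_i)$. Any countable $\Q$-subalgebra containing $\kappa$ has a prime ideal which avoids $\kappa$, and so has a homomorphism to $\C$ which is non-zero on $\kappa$.

We take the subalgebra to contain the structure constants of $H^{ev}(E_i)$ and the coordinates of $p_1$, in the basis of \S\ref{sec:families}. Applying the homomorphism gives a commutative $\C$-algebra $\cH$ of dimension $\chi(X)$. It has elements $p_1,e,\tilde x$ and a linear form $\int$. They satisfy \eqref{eq:classical}, the second formula holding in each degree separately. The value of $\kappa$, computed in $\cH$, is non-zero.

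\subsection{Differential equations}

Let $X$ be of elliptic type. By Proposition \ref{prop:subalgebra}, $\cV=\C\oplus\tilde U_\C$ is a subalgebra of $\cH$ containing $\epsilon^2$. The form $\int$ vanishes on $\cV$.

We also include in our countable subalgebra the elements $\sum_{c\in U}g(c)\langle u^m\rangle_c$, for all $m$ and all rational polynomials $g$ on $U$. These are finite sums on each $B_i$, by Lemma \ref{lem:finite}. Then $g\mapsto\sum_{c\in U}\langle g(w)\rangle_c$ specialises to a linear functional $\nu$ on the polynomial functions of $w\in\cV$. Define a formal power series on $\cV^*$ by
\[
\tau(\sigma)=\nu(\ee^{\sigma(w)}).
\]
It is even or odd, by \eqref{eq:conj}. On the hyperplane $\sigma(1)=0$ it restricts to the Seiberg--Witten series
\[
f(\sigma)=\sum_cSW(c)\,\ee^{\sigma(\tilde c)/2}\ne0 .
\]

Let $\alpha$ run over the algebra homomorphisms $\cV\to\C$, and let $\cH=\bigoplus\cH_\alpha$ be the corresponding decomposition. Choose $\epsilon_\alpha$ with $\epsilon_\alpha^2=\alpha(\epsilon^2)$, and put
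\[
k_\alpha=\tfrac1{12}\dim\cH_\alpha>0,\qquad m_\alpha=\partial_\alpha\tau/\tau .
\]
Here $\partial_\alpha$ is the derivative in the direction $\alpha\in\cV^*$, and $m_\alpha$ lies in the fraction field of the power series ring. It is odd in $\sigma$. Since $2\chi(X)+3\sigma(X)=0$, we have $\sum k_\alpha=\chi_h\ge2$.

Write $\hat A=\hat A(\epsilon^2,e)=\hat A(\epsilon^2,0)+e\,Q(\epsilon^2,e)$, so that $Q(0,0)=1/12$. The trace formula in \eqref{eq:classical} gives, for $x\in\cV$,
\begin{equation}\label{eq:I}
t^{-2}\int x\,\hat A(t^2\epsilon^2,t^2e)=\sum_\alpha\alpha(x)I_\alpha(t),\qquad I_\alpha(t)=\sum_\lambda Q(t^2\epsilon_\alpha^2,t^2\lambda).
\end{equation}
Here $\lambda$ runs over the eigenvalues of $e$ on $\cH_\alpha$, with multiplicity. The series $I_\alpha$ is even, and $I_\alpha(0)=k_\alpha$.

The passage from Chern character to equivariant Euler class is the injective map
\[
\sum_{n\ge0}F_nt^n\longmapsto z^{F_0}\exp\sum_{n\ge1}(-1)^{n-1}(n-1)!\,F_nz^{-n}.
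\]
It takes sums to products, and multiplication by $\ee^{at}$ to the shift $z\mapsto z+a$. Let $\Gamma_\alpha(z)$ be the image of $I_\alpha$. It is $z^{k_\alpha}$ times an even series in $z^{-1}$. Put
\[
R_\alpha(z;x,y)=\frac{\Gamma_\alpha(z+x-y+\epsilon_\alpha)\,\Gamma_\alpha(z+x-y-\epsilon_\alpha)}{\Gamma_\alpha(z+x)\,\Gamma_\alpha(z-y)}\in\C[x,y][[z^{-1}]].
\]
Finally, let $\mathbb E(g)=\nu(g\,\ee^{\sigma(w)})/\tau$. Then $\mathbb E(1)=1$, and the $n$-th cumulant of $\alpha(w)$ with respect to $\mathbb E$ is $\partial_\alpha^{n-1}m_\alpha$.

\begin{proposition}\label{prop:riccati}
With independent variables $z_\alpha$, we have
\begin{equation}\label{eq:hirota}
(\mathbb E\otimes\mathbb E)\prod_\alpha R_\alpha\big(z_\alpha;\alpha(w_1),\alpha(w_2)\big)=1 .
\end{equation}
In particular,
\begin{equation}\label{eq:riccati}
(k_\alpha-1)\,\partial_\alpha m_\alpha=\epsilon_\alpha^2-m_\alpha^2,\qquad\partial_\beta m_\alpha=0\quad(\beta\ne\alpha).
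\end{equation}
\end{proposition}
\begin{proof}
Take $\xi,\Lambda\in U$. By Proposition \ref{prop:ellsupport}, a non-null triple has height at most zero, with equality exactly when it lies in $U^3$. So \eqref{eq:two} holds in every admissible family, summed over all triples in $U^3$ with sum $\Lambda$. Multiply by polynomials in $\Lambda$, sum over $\Lambda$ and specialise. This gives
\[
\nu^{\otimes3}\big(\ee^{\sigma(w_1+w_2+w_3)}(R_{12}-1)\big)=0 .
\]
Dividing by $\tau^3$ gives $(\mathbb E\otimes\mathbb E)R_{12}=1$. By \eqref{eq:N} and \eqref{eq:I}, $R_{12}$ is the product in \eqref{eq:hirota} with $z_\alpha=z_{12}+\alpha(\tilde\xi)$.

Each coefficient of this identity is polynomial in $\xi$, so it holds for $\xi\in U_\C$. By translating $z_{12}$, it holds with $\tilde\xi$ replaced by any element of $\cV$. The $\alpha$ are linearly independent. Separating terms by total degree in $z_{12}$ and $\tilde\xi$ therefore gives \eqref{eq:hirota}.

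Dropping the subscript, we have
\[
R=1+\frac{k(x-y)}z+\frac k{2z^2}\big((k-2)(x-y)^2+x^2+y^2-2\epsilon^2\big)+\cdots .
\]
The coefficients of $z_\alpha^{-2}$ and $z_\alpha^{-1}z_\beta^{-1}$ in \eqref{eq:hirota} now give \eqref{eq:riccati}.
\end{proof}

\begin{lemma}\label{lem:small}
If $\epsilon_\alpha\ne0$, then $k_\alpha<1$.
\end{lemma}
\begin{proof}
We drop the subscript. Since $m$ is odd, $m^2\ne\epsilon^2$. By \eqref{eq:riccati}, $k\ne1$ and $m$ is not constant. So $m$ is transcendental over $\C$. Put $\eta=\epsilon/(k-1)$.

The cumulants of $\alpha(w)$ are $P_n(m)$, where $P_1=m$ and $P_{n+1}=(\epsilon^2-m^2)P_n'/(k-1)$. So the coefficients of $(\mathbb E\otimes\mathbb E)R-1$ are polynomials in $m$ over $\C$. By \eqref{eq:hirota}, these polynomials vanish identically.

Substitute $m=\epsilon+\theta$ with $\theta^2=0$. The first cumulant becomes $\epsilon+\theta$, and for $n\geq2$ the $n$-th becomes $(-2\eta)^{n-1}\theta$. These are the cumulants of the functional
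\[
g\longmapsto g(\epsilon)+\frac\theta{2\eta}\big(g(\epsilon)-g(\epsilon-2\eta)\big).
\]
Since $R(z;\epsilon,\epsilon)=1$, we obtain $R(z;\epsilon,\epsilon-2\eta)+R(z;\epsilon-2\eta,\epsilon)=2$. That is,
\begin{equation}\label{eq:rho}
\rho(z)+\rho(-z)=2,\qquad\text{where }\ \rho(z)=\frac{\Gamma(y+\eta)}{\Gamma(y-\eta)},\quad y=z+k\eta .
\end{equation}

Compare $\rho$ with $\rho_0=(y+k\eta)/(y-k\eta)=1+2k\eta/z$. Both logarithms are odd in $y$, and they have the same leading term. If $\rho\ne\rho_0$, then $\rho/\rho_0=1+\gamma y^{-n}+O(y^{-n-2})$ with $\gamma\ne0$ and $n\ge3$ odd. The coefficient of $z^{-n-1}$ in $\rho$ is then $(2-n)k\eta\gamma\ne0$. This contradicts \eqref{eq:rho}. So $\rho=\rho_0$, which means that
\[
I(t)=\frac{\sinh(k\eta t)}{\sinh(\eta t)} .
\]

On the other hand, put $\phi(x)=(x/2)/\sinh(x/2)$. Then $\hat A(t^2\epsilon^2,t^2\lambda)=\phi(at)\phi(bt)$, where $a+b=2\epsilon$ and $ab=\lambda$. So each term of $I(t)$ in \eqref{eq:I} is
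\[
\frac{\phi(at)\phi(bt)-\phi(2\epsilon t)}{t^2\lambda}\quad(\lambda\ne0),\qquad\text{or}\qquad-\frac{\phi'(2\epsilon t)}{2\epsilon t}\quad(\lambda=0).
\]
Hence $I(t)\to0$ as $t\to\infty$ along all but finitely many rays. This forces $k<1$.
\end{proof}

\begin{proposition}\label{prop:nil}
Every $\epsilon_\alpha$ is zero.
\end{proposition}
\begin{proof}
Suppose that $\epsilon_\alpha\ne0$. Since $k_\alpha<1<\chi_h$, there is a second homomorphism $\beta$. The derivation $\partial=\partial_\alpha-\partial_\beta$ is tangent to the hyperplane $\sigma(1)=0$. Let $y_\alpha$ and $y_\beta$ be the restrictions of $m_\alpha$ and $-m_\beta$ to this hyperplane; they are defined because $f\neq0$. By \eqref{eq:riccati},
\begin{equation}\label{eq:line}
\partial f=(y_\alpha+y_\beta)f,\qquad(k_\gamma-1)\,\partial y_\gamma=\epsilon_\gamma^2-y_\gamma^2\quad(\gamma=\alpha,\beta).
\end{equation}
Also $y_\alpha^2\ne\epsilon_\alpha^2$, because $y_\alpha$ is odd. If $k_\beta=1$, then $y_\beta$ is constant.

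Consider the $\C$-algebra generated by the exponentials occurring in $f$ together with $1/f$, $y_\alpha$, $y_\beta$ and $1/(\epsilon_\alpha^2-y_\alpha^2)$. It is finitely generated and closed under $\partial$. Choose a homomorphism $\varphi$ from it to $\C$. Then $x\mapsto\sum\varphi(\partial^nx)s^n/n!$ is a homomorphism to $\C[[s]]$ which takes $\partial$ to $d/ds$. So we may read \eqref{eq:line} as a system of ordinary differential equations in $s$. In this system $f$ is a non-zero entire function and $y_\alpha$ is not constant.

It follows that $y_\alpha=\epsilon_\alpha\coth\big(\epsilon_\alpha(s-s_0)/(k_\alpha-1)\big)$ for some $s_0$. This function has infinitely many poles, each with residue $k_\alpha-1<0$. If $\epsilon_\beta\ne0$, then any poles of $y_\beta$ also have negative residues, by Lemma \ref{lem:small}. If $\epsilon_\beta=0$, then $y_\beta$ has at most one pole. In either case $f'/f$ has a pole with negative residue. This is impossible for an entire function $f$.
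\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem A]{rw}, the tautological ring of a closed manifold with only even-degree rational cohomology is finitely generated. So it suffices to show that $\kappa=\kappa_{p_1^ae^b}$ is nilpotent whenever $a+b\ge2$. Suppose that it is not, and form $\cH$ as above.

By Proposition \ref{prop:nil}, $\epsilon^2$ is nilpotent in $\cH$. The index formula in \eqref{eq:classical}, together with \eqref{eq:I}, gives
\[
\sum_\lambda Q(0,t^2\lambda)=\chi_h,
\]
where $\lambda$ runs over all the eigenvalues of $e$. Now
\[
\hat A(0,-x^2)=\phi(x)^2=1-\sum_{n\ge1}(2n-1)B_{2n}\frac{x^{2n}}{(2n)!},
\]
and the Bernoulli numbers $B_{2n}$ are non-zero. So every Taylor coefficient of $Q(0,\cdot)$ is non-zero. Hence all positive power sums of the $\lambda$ vanish, and $e$ is nilpotent.

Finally, $p_1^ae^b=(4\epsilon^2-2e)^ae^b$ is the sum of an element of $\cV$ and $e$ times a nilpotent element. So $\int p_1^ae^b=0$ by the trace formula. This contradicts the choice of $\cH$.
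\end{proof}

\section{Exotic smooth structures}\label{sec:exotic}

We first justify the symplectic examples of the introduction. Let $X$ be minimal and symplectic with $b^+>1$, and with canonical class $K\ne0$ satisfying $K^2=0$. By Taubes \cite{tau}, $X$ has simple type and $K$ is basic. Moreover, for a generic almost complex structure and any basic class $c$, the classes $(K\pm c)/2$ are represented by pseudoholomorphic curves, possibly empty, whose components have non-negative square. So for basic classes $c,c'$, the four numbers $(K\pm c)\cdot(K\pm c')$ are non-negative. Their sum is $4K^2=0$, so they all vanish and $c\cdot c'=0$. Thus $X$ is of elliptic type.

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
The surface $X$ is properly elliptic or of general type. It is indefinite by the Bogomolov--Miyaoka--Yau inequality, and is homeomorphic to $Y$ by \cite{fre}.

Equivariant connected sum gives an effective $2$-torus action with isolated fixed points on any connected sum of copies of $\CP^2$ and $\overline{\CP}{}^2$. A generic circle subgroup also has isolated fixed points. For a circle action on $Y$ with isolated fixed points and weights $(a_i,b_i)$, localisation gives
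\begin{equation}\label{eq:circle}
\kappa_{(p_1+2e)^je^{l+1}}=\sum_{i=1}^N(a_i+b_i)^{2j}(a_ib_i)^l,\qquad N=\chi(Y),
\end{equation}
where we have set the generator of $H^*(BS^1)$ equal to $1$. In particular $\kappa_{e^3}$ is not nilpotent in $R^*(Y)$. If $X$ is elliptic, it is nilpotent in $R^*(X)$ by Theorem \ref{thm:main}.

Now let $X$ be of general type. In variables $(\theta_i,e_i)$, $1\le i\le N$, put
\[
\Pi=e_1\cdots e_N\prod_{\pm}\Big(e_1\cdots e_N\sum_i\pm\frac{\sqrt{\theta_i}}{e_i}\Big),
\]
where the product is over all choices of signs. This is a homogeneous polynomial, symmetric in the $N$ pairs. So it is a polynomial in the power sums $\sum_i\theta_i^je_i^l$. Replace each power sum by $\kappa_{(p_1+2e)^je^{l+1}}$, and call the result $\kappa$.

Suppose that $\kappa$ is not nilpotent in $R^*(X)$. Form $\cH$ as in \S\ref{sec:special}, including the coordinates of $K_E$ in the countable subalgebra. Let $(\theta_i,e_i,K_i)$ be the joint eigenvalues of $p_1+2e$, $e$ and $K_E$. By the trace formula, $\Pi(\theta_i,e_i)\ne0$. In particular $e$ is invertible, and
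\[
0=\int K_E=\Tr(K_E/e)=\sum_iK_i/e_i .
\]
But $K_i^2=\theta_i$ by Theorem \ref{thm:canonical}, so one factor of $\Pi$ vanishes. This contradiction shows that $\kappa$ is nilpotent in $R^*(X)$.

For $Y$ we use a standard construction of circle actions, cf.\ \cite{fin}. Take an effective circle action with isolated fixed points on $Y_0=\#^{b^+-1}\CP^2\,\#^{b^--1}\overline{\CP}{}^2$. Take also the linear action on $S^4$ with coprime weights $(a,b)$. Remove a tubular neighbourhood of a free orbit from each, and glue equivariantly. The effect on $Y_0$ is surgery on a circle. Since $Y_0$ is simply-connected and not spin, the result is $Y$.

The two new fixed points have weights $(a,b)$ and $(a,-b)$. So each sum $\sum\pm(a_i+b_i)/(a_ib_i)$ equals $\pm2/a$ or $\pm2/b$ plus an element of a fixed finite set. For large $a$ and $b$, none of these sums is zero. By \eqref{eq:circle}, $\kappa$ is not nilpotent in $R^*(Y)$.

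In both cases a power of the class we have found is the required polynomial. Tautological classes are defined for oriented topological bundles \cite{erw}. So the powers of this polynomial are non-zero in $H^*(BHomeo(X))\cong H^*(BHomeo(Y))$, and they vanish in $H^*(BDiff(X))$.
\end{proof}

\end{document}
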